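\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{conjecture}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\def\CC{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\ZZ{\mathbb{Z}}
\def\cD{\mathcal{D}}
\def\cO{\mathcal{O}}
\def\fE{\mathfrak{E}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\SL}{SL}
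\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{Spherical objects on local projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the spherical objects supported on the zero section of the canonical bundle of $\PP^n$, for every $n$, and we determine all autoequivalences of the category in which they live. Modulo shifts and formal automorphisms, these form the monodromy group $\ZZ*\ZZ/(n+1)$ of the mirror family. We reduce an arbitrary spherical object to a simple one by twists which lower its highest $\SL_{n+1}$-weight. The main step is a vanishing theorem for the differential on the extremal weight spaces of the endomorphism complex of a rigid object.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

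Fix $n\geq 1$ and set $d=n+1$. The subject of this paper is {\em local $\PP^n$}, the Calabi--Yau $d$-fold
\[
X=\Tot\cO_{\PP^n}(-d),
\]
which is a crepant resolution of $\CC^d/\mu_d$. We write $Z\cong\PP^n$ for its zero section, $\widehat X$ for its completion along $Z$, and $\cD=\Coh_Z(X)$ for the bounded derived category of coherent sheaves supported on $Z$.

An object $E\in\cD$ is {\em spherical} if $\Ext^*(E,E)\cong\CC\oplus\CC[-d]$. Such an object defines an autoequivalence $T_E$, the spherical twist of Seidel and Thomas \cite{ST}. The first examples are
\[
S_i=\Omega^i_Z(i)[i],\qquad 0\leq i\leq n.
\]
We read their indices modulo $d$, and we abbreviate $T_{S_i}$ to $T_i$.

Following Kontsevich and Horja \cite{Hor}, one expects autoequivalences of $\cD$ to arise from monodromy in the mirror family, which is built from the hypersurfaces
\[
\Big\{z_1+\cdots+z_n+\frac{1}{z_1\cdots z_n}=c\Big\}\subset(\CC^\times)^n .
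\]
These are smooth when $c^d\neq d^d$, and $c$ matters only up to $\mu_d$. The parameter space is therefore an orbifold with fundamental group $\ZZ*\ZZ/d$. On $\cD$, the two generators of this group act by $T_0$ and by
\[
\rho:=T_0\circ(-\otimes\cO(1)).
\]
The strongest form of the expectation is that this action is faithful and accounts for all the hidden symmetry of $\cD$.

\begin{conjecture}\label{conj:main}
The shift, the functors $T_0$ and $\rho$, and the automorphisms of $\widehat X$ induce an isomorphism
\begin{equation}\label{eq:aut}
\ZZ\times(\ZZ*\ZZ/d)\times\Aut(\widehat X)\xrightarrow{\ \sim\ }\Aut(\cD).
\end{equation}
\end{conjecture}

The case $n=1$ belongs to the work of Ishii and Uehara \cite{IU}, and the case $n=2$ was conjectured by Bayer and Macr\`i \cite[\S1]{BM}. The difficulty is that an unknown autoequivalence carries $S_i$ to an unknown spherical object, which may be a long complex of sheaves on a thickening of $Z$. Our main result lists all such objects.

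\begin{theorem}\label{thm:main-intro}
Every spherical object of $\cD$ has a unique expression
\begin{equation}\label{eq:word}
T_{i_\ell}^{m_\ell}\cdots T_{i_1}^{m_1}S_{i_0}[m]
\end{equation}
in which $\ell\geq 0$, the exponents $m_1,\ldots,m_\ell$ are nonzero, and consecutive terms of the sequence $i_0,\ldots,i_\ell$ are distinct. Moreover, Conjecture \ref{conj:main} holds for every $n$.
\end{theorem}

\begin{example}\label{ex:line}
We shall see that $\rho(S_i)\cong S_{i+1}$. Since $S_0=\cO_Z$, the expression \eqref{eq:word} for the sheaf $\cO_Z(n)$ is
\[
\cO_Z(n)\cong(T_0^{-1}\rho)^nS_0\cong T_0^{-1}T_1^{-1}\cdots T_{n-1}^{-1}S_n .
\]
\end{example}

\begin{example}
Let $Y$ be a smooth minimal $d$-fold of general type, obtained from its canonical model by blowing up finitely many singular points of type $\CC^d/\mu_d$. Theorem \ref{thm:main-intro} implies that every derived autoequivalence of $Y$ is a product of a standard one and of twists supported on the exceptional divisors. See Corollary \ref{cor:gentype}.
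\end{example}

\begin{remark}
Our argument needs less than sphericity. If $\Ext^1(E,E)=0$ and every $\Ext^p(E,E)$ has dimension at most $n$, then $E$ is built from shifts of a single object of the form \eqref{eq:word}. This is Theorem \ref{thm:rigid}.
\end{remark}

\subsubsection*{Comparison with earlier work}
Bridgeland studied the t-structures on $\cD$ which come from exceptional collections \cite{Br1}, and for $n=2$ he described an open set of stability conditions \cite{Br2}. Bayer and Macr\`i \cite{BM} determined the connected component $\Stab^\dagger$ containing that set. They proved that the autoequivalences {\em preserving} $\Stab^\dagger$ form the group $\ZZ\times\Gamma_1(3)\times\Aut(\widehat X)$, where $\Gamma_1(3)\cong\ZZ*\ZZ/3$, and their conjecture is that every autoequivalence preserves it. Their analysis rests on the Dr\'ezet--Le Potier classification of stable sheaves on $\PP^2$, for which no analogue is available when $n\geq3$. We make no use of stability conditions.

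The plan of classifying spherical objects by finding a twist which lowers some measure of complexity goes back to \cite{IU}, which treats resolutions of type $A$ surface singularities. Later classifications include \cite{BDL} for 2-Calabi--Yau categories of Dynkin type, \cite{HW} for null categories of Kleinian singularities and threefold flops, and \cite{KS} for the conifold. In the geometric cases among these, the exceptional locus is a curve, whereas here it has arbitrary dimension.

\subsubsection*{Measuring complexity}
By Koszul duality, an object $E\in\cD$ is described by a vector space $M=\bigoplus_{i\in\ZZ/d}M^{[i]}$, which records the multiplicities of the $S_i$, and a differential on $M\otimes\Lambda$, where $\Lambda$ is an exterior algebra on $d$ generators. If $E$ is {\em rigid}, meaning that $\Ext^1(E,E)=0$, then $\SL_d$ acts on this data. (For exceptional objects, such equivariance was exploited by Polishchuk \cite{Pol}.) We define the {\em level} of $E$ to be the largest eigenvalue $\ell$ of the highest coroot on $M$. It will turn out to be the integer $\ell$ of \eqref{eq:word}.

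The endomorphism complex of $E$ has weights at most $2\ell+1$. If $E$ is spherical, then its cohomology has weight zero. We use this only in the two largest weights. Weight $2\ell+1$ shows that the level is attained on a single summand $M^{[i]}$, and weight $2\ell$ then shows that either $T_i$ or $T_i^{-1}$ simplifies $E$.

\subsubsection*{The key calculation}
The first of these two steps needs more than the action of $\SL_d$. A derivation $x_1\partial_j$ of $\Lambda$ takes values in an ideal of square zero. As a result, it gives rise to a one-parameter family of twisted derivations, and rigidity allows each of them to act on the endomorphism complex. From this family we extract a chain map which, in weight $2\ell+1$, measures exterior degree. The differential raises exterior degree, so it must vanish in that weight.

These operators are modeled on Manin's noncommutative symmetries of a polynomial ring \cite{Man}. Raedschelders and Van den Bergh \cite{RV} showed that the representation ring of Manin's Hopf algebra is freely generated, as a noncommutative ring, by the exterior powers, with the top one inverted. One should thus be able to recognize each factor in a tensor product of exterior powers, and Lemma \ref{lem:coefficient} does so for the one factor we need. Our proofs do not rely on that theory.

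\subsubsection*{Further directions}
We do not prove that the space of stability conditions on $\cD$ is connected. That would seem to require control of objects which are not rigid. It would also be interesting to work out the symplectic consequences of Theorem \ref{thm:rigid}. Under mirror symmetry for conic bundles, as in \cite{FSZ}, it should constrain the closed exact Lagrangians with $b_1=0$ and small Betti numbers.

\subsubsection*{Conventions}
We work over $\CC$, and we regard derived categories as pretriangulated dg categories. We write $\Hom$ for a morphism complex and $\Ext^*$ for its cohomology. The group $\Aut(\cD)$ consists of the isomorphism classes of $\CC$-linear dg autoequivalences. In an exterior algebra, $\partial_j$ denotes the odd derivation with $\partial_jx_k=\delta_{jk}$.

\section{Algebraic and categorical background}\label{sec:background}

In \S\ref{sec:mckay} we recall the description of $\cD$ by modules. In \S\ref{sec:models} we replace its objects by finite-dimensional linear algebra, equivariantly in the rigid case.

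\subsection{Twists and the McKay correspondence}\label{sec:mckay}
For a spherical object $S$, the twist and its inverse are given by
\begin{equation}\label{eq:twist}
\begin{aligned}
T_SE&=\Cone\big(\Hom(S,E)\otimes S\to E\big),\\
T_S^{-1}E&=\Cone\big(E\to\Hom(E,S)^*\otimes S\big)[-1].
\end{aligned}
\end{equation}
They satisfy $T_SS\cong S[1-d]$ and $T_{S[1]}\cong T_S$, as well as $\Phi T_S\Phi^{-1}\cong T_{\Phi S}$ for any autoequivalence $\Phi$ \cite{ST,AL}.

Let $R_k\subset\CC[y_1,\ldots,y_d]$ be the span of the monomials of degree $k$ modulo $d$, and put $R=R_0$. The following is a standard case of the McKay correspondence; see for instance \cite{Br1}.

\begin{theorem}\label{thm:mckay}
The bundle $\bigoplus_{i=0}^n\cO(i)$ is a tilting bundle on $X$, with endomorphism algebra $A=\bigoplus_{i,j\in\ZZ/d}R_{j-i}$. It identifies $\cD$ with the bounded derived category of finite length modules over the completion $\widehat A$ at the origin, and it identifies the $S_i$ with the simple modules.
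\end{theorem}

\begin{lemma}\label{lem:rho}
The functor $\rho$ is induced by the automorphism $(i,j)\mapsto(i+1,j+1)$ of $A$. In particular $\rho^d\cong\mathrm{id}$, $\rho S_i\cong S_{i+1}$, and $\rho T_i\rho^{-1}\cong T_{i+1}$.
\end{lemma}

\begin{proof}
The group $\Ext^*(\cO_Z,\cO(i))=H^{*-1}(Z,\cO(i-d))$ vanishes for $1\leq i\leq n$. For $i=d$ it is spanned by the extension $0\to\cO(d)\to\cO\to\cO_Z\to0$. Hence $\rho$, viewed as a functor on all of $\Coh(X)$, permutes $\cO,\ldots,\cO(n)$ cyclically. Its effect on the maps between these bundles can be computed on $X\setminus Z=(\CC^d\setminus0)/\mu_d$. There $T_0$ is the identity, and $-\otimes\cO(1)$ is the twist by a character of $\mu_d$.
\end{proof}

We write $\Pi\subset\Aut(\cD)$ for the subgroup generated by $T_0,\ldots,T_n$.

\subsection{Twisted complexes}\label{sec:models}
Let $V$ be a vector space with basis $x_1,\ldots,x_d$, and let $\Lambda$ be its exterior algebra. We place $V$ in cohomological degree $1$. We also use a grading by $\ZZ/d$, called {\em color} and indicated by a superscript $[i]$, in which $V$ has color $1$. The element $\delta=x_1\cdots x_d$ has degree $d$ and color $0$.

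The algebra $\Lambda$ acts by contraction on the Koszul resolutions of the simple $A$-modules. This gives quasi-isomorphisms $\Lambda^{[i-j]}\to\Hom(S_i,S_j)$ compatible with composition, so $\cD$ may be described as follows.

\begin{definition}
A {\em twisted complex} $E=(M,D)$ consists of a finite-dimensional vector space $M$, graded by degree and color, and an element $D$ of degree $1$ in the graded algebra
\[
\fE=(\End(M)\otimes\Lambda)^{[0]}=(M\otimes M^*\otimes\Lambda)^{[0]}
\]
such that $D^2=0$. Morphisms are the color-preserving $\Lambda$-linear maps between the dg modules $(M\otimes\Lambda,D)$. Thus $\Hom(E,E)$ is $\fE$, with differential the graded commutator $[D,-]$. We call $E$ {\em minimal} if $D$ vanishes modulo $\Lambda^{>0}$.
\end{definition}

The object $S_i$ corresponds to $M=\CC$ in degree $0$ and color $i$. The category $\cD$ is quasi-equivalent to the category of those twisted complexes which are homotopy equivalent to iterated cones of shifts of the $S_i$. We write $F^k$ for the part of a morphism complex having exterior degree at least $k$. Between minimal twisted complexes, the differential carries $F^k$ into $F^{k+1}$.

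\begin{definition}
A twisted complex is {\em equivariant} if $M$ is equipped with a representation of $\SL(V)$, preserving degree and color, for which $D$ is invariant. A {\em model} of an object of $\cD$ is a minimal equivariant twisted complex representing it.
\end{definition}

By the homological perturbation lemma, any twisted complex $(M,D)$ is homotopy equivalent to a minimal one with underlying space
\begin{equation}\label{eq:minimal}
H(M,\,D\bmod\Lambda^{>0}).
\end{equation}
The perturbation series is finite because $\Lambda^{>0}$ is nilpotent. If $(M,D)$ is equivariant, we may use an equivariant contraction, and we obtain a model.

\begin{lemma}\label{lem:model}
Every rigid object of $\cD$ has a model. If $\Ext^0(E,E)=\CC$, then the bigraded representation $M$ is independent of the model.
\end{lemma}

\begin{proof}
Represent the object by a minimal twisted complex $(M,D)$. The algebraic group $G=(\fE^0)^\times$ acts by conjugation on the scheme of square-zero elements of $\fE^1$. The tangent space to this scheme at $D$ consists of the cocycles, and the tangent space to the orbit consists of the coboundaries. By rigidity, the orbit of $D$ is open.

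The group $\SL(V)$ acts on the same scheme through $\Lambda$, and it permutes the open $G$-orbits. Being connected, it preserves each of them. So the stabilizer of $D$ in $G\rtimes\SL(V)$ surjects onto $\SL(V)$. This surjection splits, by Levi's theorem and the simple connectedness of $\SL(V)$. We obtain an action of $\SL(V)$ on $M\otimes\Lambda$ which commutes with $D$ and is compatible with the action on $\Lambda$. Replacing $M$ by an invariant bigraded complement to $M\otimes\Lambda^{>0}$ gives a model.

If $\Ext^0(E,E)=\CC$, then $\Ext^0$ between two models is a one-dimensional, hence trivial, representation. A generator is represented by an invariant cocycle. This is a homotopy equivalence, so its reduction modulo $\Lambda^{>0}$ is an equivariant isomorphism of the underlying spaces.
\end{proof}

\subsubsection{Weights}
We use the $\mathfrak{sl}_2$-subalgebra of $\mathfrak{sl}(V)$ containing
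\[
h=x_1\partial_1-x_d\partial_d,\qquad e=x_1\partial_d .
\]
By {\em weight} we always mean eigenvalue of $h$, and $W_m$ denotes the weight $m$ subspace of a representation $W$. For $m\geq0$, the map $e^m:W_{-m}\to W_m$ is an isomorphism, natural in $W$. The weights of $\Lambda$ are $-1,0,1$. If $U$ is the span of $x_2,\ldots,x_{d-1}$, then
\[
\Lambda_{-1}=x_d\,\Lambda(U),\qquad \Lambda_1=x_1\,\Lambda(U).
\]
In particular, $(\Lambda^k)_1\neq0$ if and only if $0<k<d$.

\begin{definition}
The {\em level} of a nonzero model $(M,D)$ is the largest weight $\ell$ of $M$. A color $i$ is {\em leading} if $M^{[i]}_\ell\neq0$.
\end{definition}

\begin{example}
For $\cO_Z(n)$ we have $M^{[i]}\cong H^0(\PP^n,\cO(n-i))$ for $0\leq i\leq n$. The level is $n$ and the only leading color is $0$. These are the length and the leftmost index of the word in Example \ref{ex:line}.
\end{example}

\section{Extremal weights of a rigid object}\label{sec:extremal}

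Throughout this section, $(M,D)$ is a model of level $\ell$ of a rigid object. The extremal weight spaces of its endomorphism complex are
\[
\fE_{\pm(2\ell+1)}=\big(M_{\pm\ell}\otimes(M^*)_{\pm\ell}\otimes\Lambda_{\pm1}\big)^{[0]} .
\]
Our goal is to show that the differential vanishes on them.

\subsection{Twisted derivations}
Write $u_s=\exp(se)$, acting on any representation; it is polynomial in $s$. On $\fE$ it is an algebra automorphism fixing $D$. By a {\em $u_s$-derivation} we mean a degree zero map $\kappa:\fE\to\fE[s]$ satisfying
\[
\kappa(\phi\psi)=\kappa(\phi)\psi+u_s(\phi)\kappa(\psi).
\]
Fix $j$ with $1<j<d$. Let $\xi_j$ be the derivation of $\fE$ given by $x_1\partial_j$ on the factor $\Lambda$ alone, and let $e_M\in\End(M)$ be the action of $e$ on $M$.

\begin{lemma}\label{lem:chainmap}
There is an element $r_s\in\fE^0[s]$ such that the map
\begin{equation}\label{eq:Xi}
\Xi_{j,s}(\phi)=\exp(se_M)\,\xi_j(\phi)+r_s\phi-u_s(\phi)\,r_s
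\end{equation}
commutes with the differential of $\fE$.
\end{lemma}

\begin{proof}
Let $I\subset\fE$ be the two-sided ideal of elements divisible by $x_1$. Then $I^2=0$ and $\xi_j(\fE)\subset I$. Since $e(\Lambda)\subset x_1\Lambda$, we also have
\[
\exp(se_M)\,\phi\equiv u_s(\phi)\exp(se_M)\pmod I .
\]
Multiplying on the right by $\xi_j(\psi)\in I$ turns this congruence into an equality. It follows that $\kappa_s(\phi):=\exp(se_M)\xi_j(\phi)$ is a $u_s$-derivation.

Applying $\kappa_s$ to $D^2=0$ gives $\kappa_s(D)D+D\kappa_s(D)=0$. So the coefficients of the polynomial $\kappa_s(D)$ are cocycles of degree $1$. By rigidity, $\kappa_s(D)=Dr_s-r_sD$ for some $r_s\in\fE^0[s]$.

The map $\phi\mapsto r_s\phi-u_s(\phi)r_s$ is also a $u_s$-derivation. Hence \eqref{eq:Xi} is a $u_s$-derivation which kills $D$. As $u_s(D)=D$, it commutes with both left and right multiplication by $D$.
\end{proof}

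\subsection{Recovering the exterior degree}
Let $\eta_j=x_j\partial_d\in\mathfrak{sl}(V)$. Unlike $\xi_j$, it is to act on all three tensor factors of $\fE$. It is therefore a chain map, and it raises weights by $1$. Let $\mathrm{pr}$ be the projection onto weight $2\ell+1$. We define a chain map
\[
\Theta:\fE_{-2\ell-1}\to\fE_{2\ell+1}
\]
as the coefficient of $s^\ell t^\ell$ in the polynomial
\[
\sum_{1<j<d}\mathrm{pr}\circ\eta_j\circ u_t\circ\Xi_{j,s-t}.
\]
We compare it with $\iota=e^{2\ell+1}/(2\ell+1)!$, which is an isomorphism between the same two complexes and preserves exterior degree.

\begin{lemma}\label{lem:coefficient}
If $\phi\in\fE_{-2\ell-1}$ has exterior degree $k$, then
\[
\Theta(\phi)\equiv-(k-1)\,\iota(\phi)\pmod{F^{k+1}}.
\]
\end{lemma}

\begin{proof}
We may take $\phi=v\otimes w\otimes\lambda$, where $v\in M_{-\ell}$, $w\in(M^*)_{-\ell}$, and $\lambda=x_d\nu$ with $\nu\in\Lambda^{k-1}(U)$. Modulo $F^{k+1}$, only the component of $r_{s-t}$ in $\End(M)\otimes\Lambda^0$ contributes. The three terms of \eqref{eq:Xi} therefore give
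\begin{equation}\label{eq:three}
u_t\,\Xi_{j,s-t}(\phi)\equiv
u_sv\otimes u_tw\otimes\xi_j\lambda\;+\;v'\otimes u_tw\otimes u_t\lambda\;-\;u_sv\otimes w'\otimes u_s\lambda
\end{equation}
for some $v'\in M[s,t]$ and $w'\in M^*[s,t]$. In the first term we used that $u_t$ fixes $\xi_j\lambda\in x_1\Lambda$.

Now apply $\eta_j$ by the Leibniz rule, and project onto $M_\ell\otimes(M^*)_\ell\otimes\Lambda_1$. All weights occurring in $u_sv$ and $u_tw$ have the parity of $\ell$, and all weights occurring in $u_s\lambda$ and $u_t\lambda$ are odd. So a term in which $\eta_j$ falls on one of these four factors is killed by the projection. In the three summands of \eqref{eq:three}, it must fall on $\xi_j\lambda$, on $v'$, and on $w'$ respectively.

The top weight components of $u_sv$, $u_tw$, $u_s\lambda$ and $u_t\lambda$ are
\[
s^\ell\frac{e^\ell v}{\ell!},\qquad t^\ell\frac{e^\ell w}{\ell!},\qquad s\,e\lambda,\qquad t\,e\lambda .
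\]
Hence the second summand contributes a multiple of $t^{\ell+1}$, and the third a multiple of $s^{\ell+1}$. Only the first affects the coefficient of $s^\ell t^\ell$, so that
\[
\Theta(\phi)\equiv\frac{e^\ell v}{\ell!}\otimes\frac{e^\ell w}{\ell!}\otimes\sum_{1<j<d}\eta_j\xi_j\lambda .
\]
By Euler's identity,
\[
\sum_{1<j<d}\eta_j\xi_j(x_d\nu)=\sum_{1<j<d}x_jx_1\partial_j\nu=-(k-1)\,x_1\nu=-(k-1)\,e\lambda .
\]
Since $\iota(\phi)=\frac{e^\ell v}{\ell!}\otimes\frac{e^\ell w}{\ell!}\otimes e\lambda$, the lemma follows. (When $d=2$, the sums are empty and $k=1$.)
\end{proof}

\begin{proposition}\label{prop:vanishing}
For a model of level $\ell$ of a rigid object, the differential of $\fE_{2\ell+1}$ is zero.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:coefficient}, the chain endomorphism $-\Theta\iota^{-1}$ of $\fE_{2\ell+1}$ preserves the filtration $F$ and acts on $F^k/F^{k+1}$ by $k-1$. It is therefore diagonalizable, and its $(k-1)$-eigenspace is a complement to $F^{k+1}$ in $F^k$. The differential preserves this eigenspace, and by minimality it also carries it into $F^{k+1}$.
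\end{proof}

\begin{corollary}\label{cor:leading}
If $E$ is rigid and $\Ext^*(E,E)_{2\ell+1}=0$, then the model has exactly one leading color.
\end{corollary}

\begin{proof}
Proposition \ref{prop:vanishing} gives $\fE_{2\ell+1}=0$. Suppose that $i\neq i'$ are both leading, and choose $0<k<d$ with $k\equiv i'-i$. The weights of $M^{[i']}$ are symmetric about zero, so $\big((M^{[i']})^*\big)_\ell\neq0$. Then $M^{[i]}_\ell\otimes\big((M^{[i']})^*\big)_\ell\otimes(\Lambda^k)_1$ is a nonzero subspace of $\fE_{2\ell+1}$.
\end{proof}

\section{Spherical twists and the level}\label{sec:twists}

The previous section singles out one color of a spherical object. We now show that twisting at this color, in one of the two directions, simplifies the object, and that twisting at any other color raises its level.

\subsection{Twisting a model}
Fix a model $E=(M,D)$ and a color $i$, and put
\[
K=\Hom(S_i,E)=(M\otimes\Lambda)^{[i]},\qquad K'=\Hom(E,S_i)=(M^*\otimes\Lambda)^{[-i]}.
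\]
Thus $K/F^1K=M^{[i]}$ and $F^dK=M^{[i]}\delta$. Composition, followed by taking the coefficient of $\delta$, defines a perfect pairing of complexes
\begin{equation}\label{eq:pairing}
K'\otimes K\to\CC[-d].
\end{equation}
It is $\SL(V)$-invariant, and it pairs exterior degree $k$ with exterior degree $d-k$.

\begin{lemma}\label{lem:twist}
The objects $T_iE$ and $T_i^{-1}E$ have models whose parts of color $j\neq i$ are $M^{[j]}$. Their parts of color $i$ are isomorphic, as representations, to $H(F^1K)$ and $H(K/F^dK)$ respectively.
\end{lemma}

\begin{proof}
The cones \eqref{eq:twist} are equivariant twisted complexes, so we may apply \eqref{eq:minimal}. Nothing changes in the colors $j\neq i$. Modulo $\Lambda^{>0}$, evaluation is the surjection $K\to M^{[i]}$, whose kernel is $F^1K$. Likewise coevaluation is the injection $M^{[i]}\to(K')^*$. Its cokernel is $(F^1K')^*$, which \eqref{eq:pairing} identifies with a shift of $K/F^dK$.
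\end{proof}

\subsection{The leading color}

\begin{proposition}\label{prop:descent}
Let $E=(M,D)$ be a model of level $\ell\geq1$ with a unique leading color $i$, and suppose that $\Ext^*(E,E)_{2\ell}=0$. Put $a=\dim M_\ell$. Then the models of $T_iE$ and $T_i^{-1}E$ from Lemma \ref{lem:twist} have level at most $\ell$. For some $b>0$, their weight $\ell$ subspaces have dimensions $a-b$ and $a+b$, in some order.
\end{proposition}

\begin{proof}
We filter $K$, $K'$ and $\fE$ in three steps, by $F^0\supset F^1\supset F^d$. In each case the two outer graded pieces have zero differential.

The weights of $M^{[j]}$ are at most $\ell-1$ for $j\neq i$. So the weights of $K$ are at most $\ell$, which bounds the levels. The outer pieces of $K_\ell$ are $N:=M_\ell$ and $N\delta$. Let $C$ be its middle piece, and put $Q=H(C)$. The connecting maps form a complex
\[
N\xrightarrow{\ \alpha\ }Q\xrightarrow{\ \beta\ }N\delta .
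\]
Write $b=\dim Q$, $p=\rk\alpha$ and $q=\rk\beta$, so that $p+q\leq b$. By Lemma \ref{lem:twist}, the two dimensions in question are $a+b-2q$ and $a+b-2p$. We must show that $\{p,q\}=\{0,b\}$ and that $b>0$.

Define $N'=(M^*)_\ell$, $C'$, $Q'$ and $\alpha':N'\to Q'$ in the same way from $K'_\ell$. By \eqref{eq:pairing}, the complex $K'_\ell$ is dual to $K_{-\ell}\cong K_\ell$, with the filtration reversed. Hence
\[
\dim N'=a,\qquad\dim Q'=b,\qquad\rk\alpha'=q .
\]

Next we describe $\fE_{2\ell}$. Its outer pieces are $N\otimes N'$ and $(N\otimes N')\delta$. In the middle piece, the source and target colors of a term are different. To reach weight $2\ell$, one of them must be $i$, and the corresponding factor must have weight $\ell$. So the middle piece is
\begin{equation}\label{eq:middle}
(C\otimes N')\oplus(N\otimes C').
\end{equation}
This is a decomposition of complexes. Indeed, let $\phi\in C\otimes N'$, so that $\phi$ has source color $i$. The components of $D$ of exterior degree less than $d$ all change color. Modulo $F^d$, neither the source nor the target color of $\phi D$ is $i$, so $\phi D$ vanishes in weight $2\ell$. The remaining term $D\phi$ is given by the differential of $C$. The other summand is symmetric.

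The first page of the spectral sequence of $\fE_{2\ell}$ is therefore
\begin{equation}\label{eq:page}
N\otimes N'\longrightarrow(Q\otimes N')\oplus(N\otimes Q')\longrightarrow(N\otimes N')\delta .
\end{equation}
Up to Koszul signs, the first map has components $\alpha\otimes1$ and $1\otimes\alpha'$. Its kernel is $\ker\alpha\otimes\ker\alpha'$, so its rank is
\[
a^2-(a-p)(a-q)=a(p+q)-pq .
\]
The second map has the same rank. To see this, note that the coefficient of $\delta$ in the supertrace of a product is an invariant perfect pairing on the complex $\fE$. It makes $\fE_{2\ell}$ dual to $\fE_{-2\ell}\cong\fE_{2\ell}$, with the filtration reversed.

No later differential enters or leaves the middle term of \eqref{eq:page}. Since $\fE_{2\ell}$ is acyclic, \eqref{eq:page} is exact there. Counting dimensions gives $2ab=2\big(a(p+q)-pq\big)$, or
\[
a(b-p-q)+pq=0 .
\]
Both summands are nonnegative and $a>0$. Hence $p+q=b$ and $pq=0$.

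Finally, if $b=0$, acyclicity would give an isomorphism $N\otimes N'\to(N\otimes N')\delta$ of degree $1$. This is impossible for a nonzero finite-dimensional graded space, because $\delta$ has degree $d\geq2$.
\end{proof}

\subsection{The other colors}
Let $E$ be spherical. By Lemma \ref{lem:model}, it has a well-defined level $\ell$. Each $\Ext^p(E,E)$ has dimension at most one, and so has weight zero. Thus Corollary \ref{cor:leading} applies to $E$, and so does Proposition \ref{prop:descent} if $\ell\geq1$.

\begin{proposition}\label{prop:ascent}
Let $E$ be spherical, of level $\ell$ and leading color $i$, and let $j\neq i$. Then $\Ext^*(S_j,E)_{\ell+1}\neq0$. For every $m\neq0$, the object $T_j^mE$ has level $\ell+1$ and leading color $j$.
\end{proposition}

\begin{proof}
Choose $0<k<d$ with $k\equiv j-i$. The complex $\Hom(S_j,E)$ has weights at most $\ell+1$, and its weight $\ell+1$ part is the nonzero space $M_\ell\otimes(\Lambda^k)_1$. This lies in a single exterior degree, so its differential vanishes. The first claim follows. By Lemma \ref{lem:twist}, so does the second claim for $m=\pm1$.

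Let $a_m$ be the dimension of the weight $\ell+1$ subspace in a model of $T_j^mE$. The colors other than $j$ are unchanged by these twists, so this subspace has color $j$. We have $a_0=0$ and $a_{\pm1}>0$. Whenever $T_j^mE$ has level $\ell+1$, Proposition \ref{prop:descent} shows that $T_j^{m\pm1}E$ have level at most $\ell+1$ and that $a_{m-1}+a_{m+1}=2a_m$. By induction, $a_{\pm m}=m\,a_{\pm1}>0$ for all $m>0$.
\end{proof}

The level now supports a ping-pong argument. (Compare Keating's proof \cite{Kea} of freeness for two twists, which uses ranks of morphism spaces instead.)

\begin{corollary}\label{cor:free}
\begin{enumerate}
\item The object \eqref{eq:word} has level $\ell$ and leading color $i_\ell$.
\item The group $\Pi$ is free on $T_0,\ldots,T_n$. Each nontrivial element takes some $S_i$ to an object of positive level.
\item For $g\in\Pi$, the object $gS_i$ is a shift of $S_j$ if and only if $i=j$ and $g\in\langle T_i\rangle$.
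\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) follows from Proposition \ref{prop:ascent} by induction on $\ell$. For (2), apply a nonempty reduced word ending in a power of $T_{i_1}$ to any $S_{i_0}$ with $i_0\neq i_1$, and use (1). For (3), write $g=wT_i^m$, where the reduced word $w$ does not end in a power of $T_i$. Then $gS_i$ is a shift of $wS_i$, which has level zero only if $w$ is empty.
\end{proof}

\section{Spherical objects and autoequivalences}\label{sec:main}

We can now assemble the calculations above. We treat objects first, then autoequivalences of $\cD$, and finally an application to projective varieties.

\subsection{Classification of objects}

\begin{theorem}\label{thm:rigid}
Let $E\in\cD$ be a nonzero rigid object with $\dim\Ext^p(E,E)\leq n$ for all $p$. Then there are $g\in\Pi$ and $i\in\ZZ/d$ such that $gE$ is an iterated cone of shifts of $S_i$. If $E$ is spherical, then $gE$ is a shift of $S_i$.
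\end{theorem}

\begin{proof}
Every object $gE$ satisfies the same hypotheses, and it has a model by Lemma \ref{lem:model}. Among all models of all these objects, choose $(M,D)$ so that the pair $(\ell,\dim M_\ell)$ is lexicographically minimal, where $\ell$ is the level.

A representation of $\SL(V)$ of dimension less than $d$ is trivial. So the cohomology of $\fE$ has weight zero, and Corollary \ref{cor:leading} gives a unique leading color $i$. If $\ell\geq1$, then Proposition \ref{prop:descent} contradicts minimality. Hence $\ell=0$, and all of $M$ has color $i$. Then $D=\gamma\otimes\delta$, where $\gamma\in\End(M)$ has degree $1-d$ and is in particular nilpotent. This proves the first claim.

The complex $\fE$ now has the form $\End(M)\to\End(M)\delta$, so the dimension of its cohomology is twice that of the kernel of this map. The kernel contains the identity. It also contains a homogeneous rank one map $f$ with $f\gamma=\gamma f=0$, since $\gamma$ is nilpotent. If $E$ is spherical, these two maps must be proportional, so $\dim M=1$.
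\end{proof}

Together with Corollary \ref{cor:free}, this proves the first half of Theorem \ref{thm:main-intro}. Equivalently, the map $(i,g)\mapsto gS_i$ induces a bijection
\begin{equation}\label{eq:bijection}
\bigsqcup_{i\in\ZZ/d}\Pi/\langle T_i\rangle\ \xrightarrow{\ \sim\ }\ \{\text{spherical objects up to isomorphism and shift}\}.
\end{equation}

\subsection{The autoequivalence group}
Consider the bipartite graph whose vertices are the elements of $\Pi$ and the spherical objects up to shift, with $g\in\Pi$ joined to $gS_0,\ldots,gS_n$. By \eqref{eq:bijection}, this is the Bass--Serre tree \cite{Ser} of the free product $\Pi=\langle T_0\rangle*\cdots*\langle T_n\rangle$.

\begin{lemma}\label{lem:neighbor}
If $E,E'$ are spherical and $\dim\Ext^*(E,E')=d$, then they have a common neighbor in this tree.
\end{lemma}

\begin{proof}
After applying an element of $\Pi$ and shifting, we may assume that $E=S_j$. Write $E'$ in the form \eqref{eq:word}. After applying a power of $T_j$, we may assume that either $\ell=0$ or $i_\ell\neq j$. If $\ell=0$, then $1\in\Pi$ is a common neighbor. Otherwise, Proposition \ref{prop:ascent} shows that $\Ext^*(E,E')$ has a vector of weight $\ell+1\geq2$. But a representation of $\SL(V)$ of dimension $d$ is trivial, $V$, or $V^*$, and none of these has such a vector.
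\end{proof}

\begin{proposition}\label{prop:simples}
Let $\Phi$ be a $\CC$-linear exact autoequivalence of the homotopy category of $\cD$. Then there are $g\in\Pi$, $k\in\ZZ/d$ and $m\in\ZZ$ such that $\Phi(S_i)\cong g\rho^kS_i[m]$ for all $i$.
\end{proposition}

\begin{proof}
The objects $E_i=\Phi(S_i)$ are distinct vertices of the tree. Since $\Ext^*(S_{i+1},S_i)=V[-1]$, Lemma \ref{lem:neighbor} gives a common neighbor $g_i$ of $E_i$ and $E_{i+1}$. The vertices $g_i$ and $g_{i-1}$ are both adjacent to $E_i$. They are also joined by the walk $g_i,E_{i+1},g_{i+1},\ldots,E_{i-1},g_{i-1}$, which avoids $E_i$. In a tree, this forces $g_i=g_{i-1}$.

Let $g$ be the common value. Then $E_i\cong gS_{\pi(i)}[m_i]$ for some permutation $\pi$ and integers $m_i$. Choose $0<k_i<d$ with $k_i\equiv\pi(i+1)-\pi(i)$. The space $\Ext^*(S_{\pi(i+1)},S_{\pi(i)})=\Lambda^{k_i}$ lies in degree $k_i$, while $\Ext^*(E_{i+1},E_i)$ lies in degree $1$. Hence
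\[
k_i=1+m_i-m_{i+1}.
\]
Summing over $i\in\ZZ/d$ gives $\sum k_i=d$, so every $k_i$ equals $1$. Thus $\pi$ is a rotation and the $m_i$ are all equal.
\end{proof}

Here is the second half of Theorem \ref{thm:main-intro}.

\begin{theorem}\label{thm:aut}
The map \eqref{eq:aut} is an isomorphism of groups.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:appendix}, the group $\Aut(\widehat X)$ is identified with the subgroup of $\Aut(\cD)$ fixing every $S_i$, and it commutes with $T_0$ and $\rho$. Together with Lemma \ref{lem:rho}, this shows that \eqref{eq:aut} is a homomorphism. It is surjective by Proposition \ref{prop:simples}.

Each element of $\ZZ*\ZZ/d$ can be written as $w\rho^k$, where $w$ is a reduced word in the conjugates $T_i=\rho^iT_0\rho^{-i}$. Suppose that $[m]\circ w\rho^k\circ\psi$ is the identity, with $\psi\in\Aut(\widehat X)$. Then $w$ takes every $S_i$ to an object of level zero, so $w$ is empty by Corollary \ref{cor:free}. Evaluating on $S_0$ gives $k=0$ and $m=0$, and hence $\psi=1$.
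\end{proof}

Proposition \ref{prop:simples} does not require $\Phi$ to have a dg lift. We therefore also obtain the conjecture of Bayer and Macr\`i in its original form.

\begin{corollary}
For $n=2$, every $\CC$-linear exact autoequivalence preserves $\Stab^\dagger$.
\end{corollary}

\begin{proof}
The shift, $T_0$ and $-\otimes\cO(1)$ preserve $\Stab^\dagger$ \cite[Theorem 3]{BM}. An autoequivalence fixing every $S_i$ fixes each stability condition whose heart is generated by the $S_i$. These are among the algebraic stability conditions of \cite{Br2}, which lie in $\Stab^\dagger$.
\end{proof}

\subsection{Varieties of general type}
An autoequivalence of a smooth projective variety $Y$ is {\em standard} if it lies in $\ZZ\times(\Pic(Y)\rtimes\Aut(Y))$. The passage from local to global below follows the treatment of surfaces in \cite{IU}.

\begin{corollary}\label{cor:gentype}
Let $Y_0$ be a projective variety of dimension $d$ with ample canonical bundle, whose singularities are $r$ points formally isomorphic to the origin of $\CC^d/\mu_d$. Let $f:Y\to Y_0$ be the blowup of these points. Then the twists in spherical objects supported on the exceptional divisors generate a normal subgroup $\Pi^r\subset\Aut(\Coh(Y))$. Every autoequivalence is the product of an element of $\Pi^r$ and a standard one.
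\end{corollary}

\begin{proof}
For $y\in Y_0$, let $\cD_y$ be the category of objects supported on $f^{-1}(y)$. It depends only on the formal neighborhood of this fiber, so $\cD_y\cong\cD$ when $y$ is singular. Twists at different singular points commute, and each acts trivially on the category at the other point. So we obtain an embedding of $\Pi^r$. By \eqref{eq:bijection}, its image contains the twist in every spherical object supported on an exceptional divisor.

An autoequivalence $\Phi$ induces an automorphism of the canonical ring, compatible with the natural maps $E\to E\otimes\omega_Y^m$ defined by pluricanonical sections (\cite[Proposition 6.1]{Huy}, \cite[\S4]{Tod}). An object is supported on the zero locus of a section exactly when some power of that section acts on it by zero. Since $Y_0$ is the canonical model of $Y$, it follows that $\Phi$ permutes the $\cD_y$ according to an automorphism of $Y_0$. In particular, $\Phi$ normalizes $\Pi^r$. The automorphism of $Y_0$ lifts to $Y$, so we may assume that $\Phi$ preserves each $\cD_y$.

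If $y$ is a smooth point, then $\Phi(\cO_y)$ is supported at a point, has only scalar endomorphisms, and has no negative self-extensions. It is therefore a shifted skyscraper sheaf \cite[Lemma 4.5]{Huy}. If $y$ is singular, Theorem \ref{thm:aut} writes $\Phi|_{\cD_y}$ as a product of an element of $\Pi$, a power of $-\otimes\cO(1)$, a shift, and an automorphism of $\widehat X$. After composing with an element of $\Pi^r$, we may thus assume that $\Phi$ takes every skyscraper sheaf to a shifted skyscraper sheaf. Such an equivalence is standard \cite[Corollaries 5.23 and 6.14]{Huy}.
\end{proof}

\appendix
\section{Autoequivalences fixing the simple objects}

This appendix supplies the Morita theory used in Theorem \ref{thm:aut}. Let $\widehat R$ be the completion of $R$ at the origin. It is the center of $\widehat A$, and hence the center of the abelian category of finite length $\widehat A$-modules. It is also the ring of functions on $\widehat X$, and $\widehat X$ is recovered by completing the blowup of $\Spec\widehat R$ at its closed point. So $\Aut(\widehat X)$ is identified with the group of $\CC$-algebra automorphisms of $\widehat R$.

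\begin{proposition}\label{prop:appendix}
Pushforward identifies $\Aut(\widehat X)$ with the group of those $\Phi\in\Aut(\cD)$ for which $\Phi(S_i)\cong S_i$ for all $i$. This group commutes with $T_0$ and $\rho$.
\end{proposition}

\begin{proof}
An automorphism of $\widehat X$ preserves $Z$ and the homogeneous bundles $\Omega_Z^i(i)$. So it fixes each $S_i$ and commutes with $T_0$. It also preserves $\cO(1)$, because the vanishing of $H^1(Z,\cO(kd))$ for $k\geq1$ implies that a line bundle on $\widehat X$ is determined by its restriction to $Z$. Hence it commutes with $\rho$. The automorphism can be recovered from its action on the center $\widehat R$, so the map to $\Aut(\cD)$ is injective.

Conversely, suppose that $\Phi$ fixes each $S_i$. Then $\Phi$ is t-exact for the t-structure of Theorem \ref{thm:mckay}. After composing with an element of $\Aut(\widehat X)$, we may assume that it acts trivially on the center $\widehat R$. We claim that $\Phi$ is then the identity.

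The functor $\Phi$ extends t-exactly to the Ind-completion of $\cD$, which is the derived category of $\widehat A$-modules that are unions of finite length submodules. It therefore fixes the injective hull $I_i$ of each $S_i$. By Matlis duality, the derived endomorphism algebra of $\bigoplus I_i$ is $\widehat A$, in degree zero. Since $\widehat A$ has finite global dimension, $\cD$ lies in the pretriangulated hull of the $I_i$. So $\Phi$ is induced by an $\widehat R$-linear automorphism $\varphi$ of $\widehat A$ fixing the diagonal idempotents $\varepsilon_i$.

Each $\varepsilon_i\widehat A\varepsilon_j$ is a finitely generated torsion-free module of rank one over the normal domain $\widehat R$. Hence $\varphi$ acts on it by a unit $c_{ij}\in\widehat R^\times$. Multiplicativity gives $c_{ij}c_{jk}=c_{ik}$. Thus $\varphi$ is conjugation by $\sum_ic_{i0}\varepsilon_i$, and $\Phi$ is isomorphic to the identity.
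\end{proof}

\begin{thebibliography}{BDL}

\bibitem[AL]{AL} R.~Anno and T.~Logvinenko, \emph{Spherical DG-functors}, J. Eur. Math. Soc. \textbf{19} (2017).

\bibitem[BDL]{BDL} A.~Bapat, A.~Deopurkar, and A.~Licata, \emph{Spherical objects and stability conditions on 2-CY quiver categories}, Math. Z. \textbf{303} (2023).

\bibitem[BM]{BM} A.~Bayer and E.~Macr\`i, \emph{The space of stability conditions on the local projective plane}, Duke Math. J. \textbf{160} (2011).

\bibitem[Br1]{Br1} T.~Bridgeland, \emph{t-structures on some local Calabi--Yau varieties}, J. Algebra \textbf{289} (2005).

\bibitem[Br2]{Br2} T.~Bridgeland, \emph{Stability conditions on a non-compact Calabi--Yau threefold}, Comm. Math. Phys. \textbf{266} (2006).

\bibitem[FSZ]{FSZ} B.~Fang, Y.~Sun, and P.~Zhou, \emph{Homological mirror symmetry for conic bundle}, arXiv:2605.16040.

\bibitem[HW]{HW} W.~Hara and M.~Wemyss, \emph{Spherical objects in dimensions two and three}, arXiv:2205.11552.

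\bibitem[Hor]{Hor} R.~P.~Horja, \emph{Hypergeometric functions and mirror symmetry in toric varieties}, arXiv:math/9912109.

\bibitem[Huy]{Huy} D.~Huybrechts, \emph{Fourier--Mukai transforms in algebraic geometry}, Oxford University Press, 2006.

\bibitem[IU]{IU} A.~Ishii and H.~Uehara, \emph{Autoequivalences of derived categories on the minimal resolutions of $A_n$-singularities on surfaces}, J. Differential Geom. \textbf{71} (2005).

\bibitem[Kea]{Kea} A.~Keating, \emph{Dehn twists and free subgroups of symplectic mapping class groups}, J. Topol. \textbf{7} (2014).

\bibitem[KS]{KS} A.~Keating and I.~Smith, \emph{Symplectomorphisms and spherical objects in the conifold smoothing}, arXiv:2301.10525.

\bibitem[Man]{Man} Yu.~I.~Manin, \emph{Quantum groups and noncommutative geometry}, Centre de Recherches Math\'ematiques, Montr\'eal, 1988.

\bibitem[Pol]{Pol} A.~Polishchuk, \emph{$K$-theoretic exceptional collections at roots of unity}, J. K-Theory \textbf{7} (2011).

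\bibitem[RV]{RV} T.~Raedschelders and M.~Van den Bergh, \emph{The Manin Hopf algebra of a Koszul Artin--Schelter regular algebra is quasi-hereditary}, Adv. Math. \textbf{305} (2017).

\bibitem[ST]{ST} P.~Seidel and R.~Thomas, \emph{Braid group actions on derived categories of coherent sheaves}, Duke Math. J. \textbf{108} (2001).

\bibitem[Ser]{Ser} J.-P.~Serre, \emph{Trees}, Springer, 1980.

\bibitem[Tod]{Tod} Y.~Toda, \emph{Fourier--Mukai transforms and canonical divisors}, Compos. Math. \textbf{142} (2006).

\end{thebibliography}

\end{document}
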